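\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bm}{\mathbf m}
\newcommand{\bw}{\mathbf w}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\sums}{\sideset{}{^*}\sum}
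\DeclareMathOperator{\tr}{tr}

\title[M\"obius function and the two halves of the digits]
{Sums with the M\"obius function twisted by arbitrary functions
of the two halves of the digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $q\times q$ matrix with entries $\mu(a+qb)$, $0\le a,b<q$,
has operator norm $O(q^{1-\delta})$ for an absolute constant $\delta>0$.
The same holds for the Liouville function and, after a main term is removed,
for the von Mangoldt function. For these bilinear forms, a direct application
of the Generalized Riemann Hypothesis gives only the trivial bound.
It follows that the M\"obius function has exponentially small correlation with
every function of $n$ binary digits that can be computed with $o(n)$ bits of
communication between the two halves of the digits, or by a one-tape Turing
machine in time $o(n^2)$. We also obtain a power saving for all Fourier--Walsh
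coefficients of $\mu$, and we show that infinitely many primes are
concatenations of two primes of equal length.
\end{abstract}

\maketitle

\section{Introduction}

Sarnak's program~\cite{Sarn} asks for which bounded functions $F$ of low
complexity one has
$$
\sum_{m\le x}\mu(m)F(m)=o(x).
$$
Kalai proposed to measure complexity by the cost of computing $F(m)$ from the
binary digits of $m$; see~\cite{KKV} for an account. Green~\cite{Green} settled
the case of bounded depth circuits. His proof rests on bounds for
$$
M(x,\chi)=\sum_{m\le x}\mu(m)\chi(m)
$$
with characters $\chi$ modulo a power of two. Banks and Shparlinski~\cite{BaSh}
strengthened these bounds and extended them to other powerful moduli. One of
their applications concerns the Fourier--Walsh coefficients
$$
\widehat\mu_n(\mathcal A)=\sum_{x<2^n}\mu(x)\prod_{j\in\mathcal A}(1-2x_j),
\qquad \mathcal A\subseteq\{0,\ldots,n-1\},
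$$
where $x_j$ are the binary digits of $x$. Bourgain~\cite{Bour} proved,
uniformly in $\mathcal A$, that
\begin{equation}\label{eq:Bour}
\widehat\mu_n(\mathcal A)\ll 2^{n-n^{1/10}},
\qquad\text{and}\qquad
\widehat\mu_n(\mathcal A)\ll 2^{n-cn/(\log n)^2}
\end{equation}
under the Generalized Riemann Hypothesis (GRH). Kalai, Kumar and
Volk~\cite{KKV} have recently used Bourgain's estimates to treat several
classes of algebraic circuits.

The sums $M(x,\chi)$ are no longer the obstacle, because of the following
theorem of OpenAI~\cite{QRH}.

\begin{theorem}[\cite{QRH}]\label{thm:QRH}
No Dirichlet $L$-function has a zero with $\Re s>7/8$.
\end{theorem}

A proof of GRH itself has since been announced (see~\cite{Liu}); we do not
use it. What remains is the passage from characters to computation. Two methods
have been used for this. One expands $F$ in Walsh functions or additive
characters. The other, due to Mauduit and Rivat~\cite{MR} and extended by
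M\"ullner~\cite{Mull} to all automatic sequences, uses a recursion that $F$
satisfies digit by digit. Both need detailed information about $F$.

We show that one coarse property suffices: that little information passes
between the lower and the upper half of the digits. The computation within each
half may be arbitrary. Our main result bounds
\begin{equation}\label{eq:bil}
\sum_{a,b=0}^{q-1}\alpha(a)\beta(b)\mu(a+qb)
\end{equation}
with a power saving, for all weights $\alpha,\beta$ and every $q$.

This problem lies just beyond the direct reach of GRH. Let $\alpha,\beta$ be
bounded. Expanding $\alpha$ in characters modulo $q$ costs a factor $q^{1/2}$.
Expanding $\beta(\lfloor m/q\rfloor)$ in the functions $m^{it}$ costs another
$q^{1/2}$. Square-root cancellation in each of the resulting sums then
bounds~\eqref{eq:bil} by $q^{2+\eps}$, which is trivial. The circle method
does not help either, since the map $(a,b)\mapsto a+qb$ is injective. This
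separates~\eqref{eq:bil} from the problem for $a+b$, whose communication
complexity was studied by Shparlinski~\cite{Shp}. We know of no earlier power
saving for~\eqref{eq:bil}, even under GRH. The closest result in form is the
theorem of Green and Sawhney~\cite{GS}, which allows general weights on both
variables of $a^2+4b^2$; its method is different.

\section{Main results}

We use $O$, $\ll$, $\gg$ and $\asymp$ in the usual way. Arithmetic functions
vanish at $0$. We write $\lambda$ for the Liouville function, $\tau$ for the
divisor function, $\e(t)=e^{2\pi it}$ and $\e_q(t)=\e(t/q)$. The Ramanujan sum
is $\fc_c(n)=\sum^*_{r\bmod c}\e(rn/c)$, where the star restricts to reduced
classes.

For an arithmetic function $F$ and an integer $q\ge2$, let $\|F\|_q$ be the
operator norm of the matrix $(F(a+qb))_{0\le a,b<q}$. Thus $\|F\|_q$ is the
least number such that
$$
\biggl|\sum_{a,b=0}^{q-1}\alpha(a)\beta(b)F(a+qb)\biggr|
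\le\|F\|_q\,\|\alpha\|_2\|\beta\|_2
$$
for all complex $\alpha,\beta$. For bounded $F$ the trivial bound is
$\|F\|_q\ll q$.

\begin{theorem}\label{thm:mu}
There is an absolute constant $\delta>0$ such that, for all $q\ge2$,
$$
\|\mu\|_q\ll q^{1-\delta}\qquad\text{and}\qquad\|\lambda\|_q\ll q^{1-\delta}.
$$
\end{theorem}

For primes there is a main term, which accounts for the distribution of
$\alpha$ and $\beta$ in progressions to small moduli. Let $\chi_0$ be the
principal character modulo $q$, and put
$$
\Lambda_q^\sharp(n)=\chi_0(n)\frac q{\varphi(q)}
\sum_{\substack{c\le q^{1/4}\\ (c,q)=1}}\frac{\mu(c)}{\varphi(c)}\fc_c(n).
$$

\begin{theorem}\label{thm:Lambda}
There is an absolute constant $\delta>0$ such that, for all $q\ge2$,
$$
\|\Lambda-\Lambda_q^\sharp\|_q\ll q^{1-\delta}.
$$
\end{theorem}

\begin{remark}
The proofs use Theorem~\ref{thm:QRH} only in Section~\ref{sec:short}, and any
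fixed half-plane would do. Such an input is necessary. Indeed, let $q$ be a
multiple of the modulus of $\chi$ close to $x^{1/2}$, and take $\alpha=\chi$.
Then Theorem~\ref{thm:mu} gives $M(x,\chi)\ll x^{1-\delta/2}$ for large $x$.
The value of $\delta$ that we obtain is small, and we do not compute it.
\end{remark}

\section{Applications}

Let $n/2\le i\le(1+\delta/2)n/2$. Call a function on $\{0,\ldots,2^n-1\}$ a
\emph{product at the cut $i$} if it has the form
$\alpha(x\bmod2^i)\beta(\lfloor x/2^i\rfloor)$ with $|\alpha|,|\beta|\le1$.
For such a function $F$, Theorem~\ref{thm:mu} with $q=2^i$ gives
\begin{equation}\label{eq:cut}
\sum_{x<2^n}\mu(x)F(x)\ll2^{(1-\delta)i+n/2}\le2^{(1-\delta/4)n}.
\end{equation}
A Walsh function is a product at every cut. Hence we improve both bounds
in~\eqref{eq:Bour}.

\begin{corollary}
Uniformly in $\mathcal A$ we have
$\widehat\mu_n(\mathcal A)\ll2^{(1-\delta/4)n}$.
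\end{corollary}

The same inequality covers much larger classes.

\begin{corollary}\label{cor:comp}
There is an absolute constant $c>0$ such that
$$
\sum_{x<2^n}\mu(x)F(x)\ll2^{(1-c)n}
$$
whenever $F:\{0,\ldots,2^n-1\}\to\{\pm1\}$ is computed from the binary digits by
one of the following:
\begin{itemize}
\item[$(i)$] two players, who hold the lowest $\lceil n/2\rceil$ digits and the
remaining digits, and who exchange at most $cn$ bits;
\item[$(ii)$] an algorithm that reads the digits in order $P$ times, in either
direction, with $S\ge1$ bits of memory, where $PS\le cn$;
\item[$(iii)$] a circuit of any depth with at most $cn/\log n$ gates, each of
which is a symmetric function (such as majority) of some literals and some
earlier gates;
\item[$(iv)$] a one-tape Turing machine with $Q\ge2$ states that halts within
$cn^2/\log Q$ steps.
\end{itemize}
\end{corollary}

\begin{proof}
By~\eqref{eq:cut} it suffices to write $F$ as a sum of $O(n2^{O(cn)})$ products
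at admissible cuts, and then to take $c$ small. In case~$(i)$ we group the
inputs by transcript and output. Case~$(ii)$ reduces to~$(i)$ by sending the
memory across the cut. In case~$(iii)$ the players evaluate the gates in turn,
exchanging $O(\log n)$ bits for each.

For~$(iv)$ we use Hennie's crossing sequences~\cite{Henn}. For large $n$ there
are $\gg n$ admissible cuts. So on each input one of them is crossed at most
$\ell$ times, where $\ell\ll cn/\log Q$. Group the inputs by the leftmost such
cut $i$, by the sequence of states in which the head crosses it, and by the
output. Given this sequence, the computation on either side of $i$ depends only
on the digits on that side. The indicator of each group is therefore a product
at $i$, and there are $O(nQ^\ell)$ groups.
\end{proof}

Case~$(ii)$ includes all automata with $2^{O(cn)}$ states, even when the
transitions depend on the position. In case~$(iv)$, the order $n^2$ is the
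limit of the crossing sequence method for any function. We also note that, by
Forster's theorem~\cite{For}, the matrix $(\lambda(a+qb))$ has sign-rank
$\gg q^\delta$. So the communication complexity of $\lambda$ is linear in $n$
even with unbounded error.

Theorem~\ref{thm:Lambda} counts primes whose two halves lie in prescribed sets.
We give one example.

\begin{corollary}\label{cor:concat}
There is an absolute constant $c>0$ such that, for all even $q$,
$$
\sum_{q/2\le a,b<q}\Lambda(a)\Lambda(b)\Lambda(a+qb)
=\frac{q^2}4\cdot\frac q{\varphi(q)}\prod_{p\nmid q}
\Bigl(1-\frac1{(p-1)^2}\Bigr)+O(q^{2-c}).
$$
In particular, for every large $k$ some prime is the decimal concatenation of
two $k$-digit primes.
\end{corollary}

\begin{proof}
Put $A(\theta)=\sum_{q/2\le a<q}\Lambda(a)\e(a\theta)$. By
Theorem~\ref{thm:Lambda} the sum equals
$$
\frac q{\varphi(q)}\sum_{\substack{d\le q^{1/4}\\(d,q)=1}}
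\frac{\mu(d)}{\varphi(d)}\sums_{r\bmod d}A(r/d)A(qr/d)+O(q^{2-\delta}\log q).
$$
By the large sieve, the terms with $d>q^{1/32}$ contribute
$O(q^{2-1/32+\eps})$. In the other terms, Theorem~\ref{thm:QRH} gives
$A(r/d)=\mu(d)q/(2\varphi(d))+O(dq^{7/8+\eps})$. It remains to complete the
series $\sum_{(d,q)=1}\mu(d)/\varphi(d)^2$. For the last assertion take
$q=10^k$; higher prime powers contribute $O(q^{3/2+\eps})$.
\end{proof}

\section{Outline of the proof}

Suppose that the norm is large, and let $\alpha,\beta$ be the top singular
vectors. We first prove an inverse theorem: $\alpha$ correlates with a Dirichlet
character on a progression of small difference. Since $\alpha$ is a singular
vector, that character is itself a good test vector. This kind of substitution
is familiar in additive combinatorics; see Manners~\cite{Mann}. We are then left
with a character sum in almost all intervals of length $q$. We bound it in
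Section~\ref{sec:short}, using Dirichlet polynomials as in~\cite{MaRa}.

For the inverse theorem we use Heath-Brown's identity~\cite{HB}. In a Type~II
sum over $mn$ with $m\le M$, we remove $\beta$ by varying $n$ in short
intervals, as Mauduit and Rivat do~\cite{MR}. What remains is a sum of matrix
coefficients of $\alpha$ over the affine group modulo $q$. When $M$ is well
inside $(q^{1/2},q)$, Parseval's identity and a lattice point count suffice
(Lemma~\ref{lem:direct}). A related use of lattices occurs in Maynard's work on
restricted digits~\cite{May}.

Two critical cases remain, and they are the main difficulty.
\begin{itemize}
\item Products of four factors of size $q^{1/2}$ force us to treat $M$ near
$q^{1/2}$, where Parseval's identity gives nothing. We show that a natural
operator is positive and examine the trace of its cube
(Lemma~\ref{lem:cube}). A cubic trace also appears, in another setting, in the
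work of Guth and Maynard~\cite{GM}. This produces many approximate symmetries of
$\alpha$, and we show that many of them lie on a line (Lemma~\ref{lem:tensor}).
That step is in the spirit of Elekes~\cite{Ele}.
\item Products of two smooth factors of size $q$ lie at the limit of the large
sieve. We split the rows of the matrix into windows, and prove that different
windows are nearly orthogonal by the Kuznetsov formula (Lemma~\ref{lem:Farey}).
\end{itemize}

\section{Conventions and a decomposition}

Fix a small absolute constant $\kappa>0$, let $q$ be large in terms of $\kappa$,
and put $K=q^\kappa$. We write
$$
A\lesssim B\qquad\text{if}\qquad|A|\ll_\kappa K^{O(1)}B,
$$
where the exponent $O(1)$ \emph{does not depend on $\kappa$}. We write
$A\approx B$ if $A\lesssim B\lesssim A$, and $O^*(B)$ for a quantity
$\lesssim B$. An exponent in a conclusion may depend on the exponents in the
hypotheses. The symbols $K_0,K_1,\ldots$ denote powers $K^C$, with $C$ large in
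terms of the exponents met up to that point. Only finitely many exponents occur,
and $\kappa$ is chosen last. Thus $q^\eta\lesssim1$ is false for each absolute
constant $\eta>0$ that we meet. Note that $\log q\lesssim1$, and
$\tau(n)\lesssim1$ for $1\le n\le q^{10}$.

Given $\alpha,\beta$ on $\{0,\ldots,q-1\}$, extend $\alpha$ with period $q$,
extend $\beta$ by zero, and put
$$
f(x)=\alpha(x)\beta(\lfloor x/q\rfloor).
$$
We call $(\alpha,\beta)$ \emph{admissible} if $|\alpha|,|\beta|\le1$ and
$\alpha(a)=0$ whenever $(a,q)>1$.

We call $\alpha$ \emph{structured} if there are positive integers $d\lesssim1$
and $k\mid(d,q)$, a character $\chi$ modulo $kq$, and an arithmetic progression
$\cP\subseteq[0,q)$ of difference $d$, such that
\begin{equation}\label{eq:struct}
\biggl|\sum_{a\in\cP}\alpha(a)\chi(a)\biggr|\gtrsim q.
\end{equation}

Dilation preserves the shape of $f$. For $l\ge1$ and $0\le a,b<q$ we have
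\begin{equation}\label{eq:dil}
f(l(a+qb))=\sum_{j=0}^{l-1}\alpha_j(a)\beta_j(b),
\end{equation}
where
$$
\alpha_j(a)=\alpha(la-jq)\mathbf 1_{\lfloor la/q\rfloor=j},
\qquad\beta_j(b)=\beta(lb+j).
$$

From now on $\varpi$ is either of the functions
$$
\mu\chi_0,\qquad \Lambda\chi_0-\Lambda_q^\sharp.
$$
A \emph{bump} is a smooth function supported on $[1/2,2]$ whose $j$th derivative
is $O_j(1)$ for every $j\ge0$. A \emph{piece} is a Dirichlet convolution
$\nu_1*\cdots*\nu_j$ with $j\le6$ and the following properties. Each $\nu_i$ is
bounded by $1$ and supported on $[N_i/2,2N_i]$, where $N_i\ge1$ and
$N_1\cdots N_j\ll q^2$. If $N_i>q^{3/4}$, then $\nu_i(n)=V_i(n/N_i)$ for a bump
$V_i$.

\begin{lemma}\label{lem:HB}
On the integers $1\le n\le4q^2$ coprime to $q$, the function $\varpi$ is a
linear combination of $\lesssim1$ pieces with coefficients $\lesssim1$.
In particular $\varpi(n)\lesssim1$ for $n\le4q^2$.
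\end{lemma}

\begin{proof}
Let $\mu'$ be the restriction of $\mu$ to $[1,(4q^2)^{1/3}]$. On $[1,4q^2]$,
Heath-Brown's identity gives
$$
\mu=3\mu'-3\mu'*\mu'*1+\mu'*\mu'*\mu'*1*1,\qquad\Lambda=\mu*\log.
$$
Since $\fc_c(n)=\sum_{m\mid(c,n)}m\mu(c/m)$, we also have
\begin{equation}\label{eq:model}
\Lambda_q^\sharp(n)=\chi_0(n)\sum_{m\mid n,\ m\le q^{1/4}}u_m^\sharp,
\qquad u_m^\sharp\ll(\log q)^3.
\end{equation}
Apply a smooth dyadic partition of unity to every factor.
\end{proof}

We also use a standard fact from the geometry of numbers
(see~\cite[Section~3.5]{TV}). If a lattice in $\RR^3$ has successive minima
$\ell_1\le\ell_2\le\ell_3$, then its covolume is $\asymp\ell_1\ell_2\ell_3$, and
the number of its points of length at most $2M$ is
\begin{equation}\label{eq:lattice}
\ll\prod_{i=1}^3(1+M/\ell_i).
\end{equation}

\section{Type II sums and the affine group}\label{sec:II}

\begin{proposition}\label{prop:II}
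Let $(\alpha,\beta)$ be admissible and let $|u_m|,|v_n|\le1$. Suppose that
$M,N$ are positive integers with
\begin{equation}\label{eq:II}
MN\lesssim q^2,\qquad
\biggl|\sum_{m\le M}\sum_{n\le N}u_mv_nf(mn)\biggr|\gtrsim q^2.
\end{equation}
There is a power $K_1$, depending only on the exponents in~\eqref{eq:II}, such
that $\alpha$ is structured whenever $q^{1/2}/K_1\le M\le q/K_1$.
\end{proposition}

The proof occupies this section. Let $\cG$ be the group of pairs $(s,\xi)$ with
$s\in(\ZZ/q\ZZ)^*$ and $\xi\in\ZZ/q\ZZ$, under the law
$(s,\xi)(s',\xi')=(ss',\xi+s\xi')$. Consider the functions on $\ZZ/q\ZZ$ that
are supported on the units, with the inner product
$\langle\phi,\psi\rangle=\EE_x\phi(x)\overline{\psi(x)}$. Here $\EE$ denotes the
average over $\ZZ/q\ZZ$. The group acts unitarily on this space by
$$
\pi(s,\xi)\phi(x)=\e_q(\xi x)\phi(sx).
$$
Put $\Phi(g)=\langle\pi(g)\alpha,\alpha\rangle$. By Parseval's identity,
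\begin{equation}\label{eq:Pars}
\sum_{\xi\bmod q}|\Phi(s,\xi)|^2\le1\qquad\text{for each }s.
\end{equation}

Let $\cM$ be the set of $m\le M$ coprime to $q$. A \emph{triple} is a vector
$\bm=(m,m',h)$ with $m,m'\in\cM$ and $|h|<M$. We attach to it the element
$g_\bm=(m'\overline m,h\overline m)$, where $m\overline m\equiv1\bmod q$. Then
\begin{equation}\label{eq:Phi}
\Phi(g_\bm)=\EE_n\,\e_q(hn)\alpha(m'n)\overline{\alpha(mn)}.
\end{equation}
Put $\theta_h=1-|h|/M$ and
$$
\Xi=\sum_\bm\theta_h|\Phi(g_\bm)|^2,\qquad
\omega(k)=\frac1q\sum_{|h|<M}\theta_h\e_q(hk).
$$
The Fej\'er kernel $\omega$ is nonnegative and even, has total mass $1$ on
$\ZZ/q\ZZ$, and satisfies $\omega(k)\gg M/q$ for $|k|\le q/(2M)$.

\begin{lemma}\label{lem:Xi}
If~\eqref{eq:II} holds and $M\le q/K_0$, then $\Xi\gtrsim M^2$.
\end{lemma}

\begin{proof}
We may enlarge $N$ so that $N\ge q$. Put $H=\lfloor q/(MK_0)\rfloor$, and split
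$[1,N]$ into $O(N/H)$ intervals $J$ of at most $H$ integers. For fixed $m$, the
function $n\mapsto\beta(\lfloor mn/q\rfloor)$ is constant on all but $O(q)$ of
them. The exceptional intervals contribute $O(MqH)=O(q^2/K_0)$
to~\eqref{eq:II}. Only $m\in\cM$ occur there, so
$$
\sum_{m\in\cM}\sum_J\biggl|\sum_{n\in J}v_n\alpha(mn)\biggr|\gtrsim q^2.
$$
Put $Z(n,k)=\sum_{m\in\cM}\alpha(mn)\overline{\alpha(m(n+k))}$. Two applications
of Cauchy's inequality give
$$
q^4\lesssim\frac{MN}H\sum_{n\le N}\sum_{|k|<H}|Z(n,k)|
\ll\frac{MN^2}{H^{1/2}}\biggl(\sum_{|k|<H}\EE_n|Z(n,k)|^2\biggr)^{1/2}.
$$
The last sum is therefore $\gtrsim M^2H\gtrsim Mq$. On the other hand,
expanding the square and using~\eqref{eq:Phi}, we find that
$\sum_{k\bmod q}\omega(k)\EE_n|Z(n,k)|^2=\Xi$.
\end{proof}

We now choose $K_1\ge K_0$ large in terms of the exponent in
Lemma~\ref{lem:Xi}. For $\bw=(w_1,w_2,w_3)\in\ZZ^3$ define the line
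$$
\cL_\bw=\{(s,\xi)\in\cG:w_1+w_2s+w_3\xi\equiv0\bmod q\}.
$$
Our next goal is to show that
\begin{equation}\label{eq:line}
\sum_{g\in\cL_\bw}|\Phi(g)|^2\gtrsim q
\qquad\text{for some $\bw\ne0$ with $|\bw|\lesssim1$.}
\end{equation}

\begin{lemma}\label{lem:direct}
If $\Xi\gtrsim M^2$ and $q^{1/2}K_1\le M\le q/K_1$, then~\eqref{eq:line} holds.
\end{lemma}

\begin{proof}
Fix $g=(s,\xi)$ and put $\mathbf z=(1,s,\xi)$. The triples with $g_\bm=g$ lie in
the lattice $\ZZ\mathbf z+q\ZZ^3$, of covolume $q^2$. By~\eqref{eq:lattice}
their number is
$$
\ll1+\frac M{\ell_1}+\frac{M^2}{\ell_1\ell_2}+\frac{M^3}{q^2}.
$$
Let $t_i\mathbf z+q\mathbf y_i$, $i=1,2$, be independent lattice vectors of
lengths $\ell_1,\ell_2$. Their cross product is $q\bw$, where
$$
\bw=\mathbf z\times(t_1\mathbf y_2-t_2\mathbf y_1)
+q\,\mathbf y_1\times\mathbf y_2.
$$
Hence $g\in\cL_\bw$ and $1\le|\bw|\le\ell_1\ell_2/q$. So the third term above is
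always at most $M^2/q$. It is at most $M^2/(qK_1)$ unless $g$ lies on a line
with $0<|\bw|\le K_1$.

Next, $\ell_1\ge\ell(s)$, the minimum of the planar lattice $\ZZ(1,s)+q\ZZ^2$.
For $t<q$ there are $O(t^2)$ values of $s$ with $\ell(s)\le t$. Indeed, for each
$m$ with $0<|m|\le t$ there are at most $3t$ pairs $(s,m')$ with
$sm\equiv m'\bmod q$ and $|m'|\le t$. Consequently
$\sum_s1/\ell(s)\ll q^{1/2}$. Using~\eqref{eq:Pars} we obtain
$$
\Xi\ll q+Mq^{1/2}+\frac{M^2}{K_1}+\frac{M^3}q
+\frac{M^2}q\sum_{0<|\bw|\le K_1}\sum_{g\in\cL_\bw}|\Phi(g)|^2.
$$
The first four terms are $O(M^2/K_1)$, and~\eqref{eq:line} follows.
\end{proof}

The next two lemmas treat the critical range $M\approx q^{1/2}$.

\begin{lemma}\label{lem:cube}
Suppose that $\Xi\gtrsim M^2$ and $M\approx q^{1/2}$. Then there is a set $\cV$
of $\gtrsim q$ triples such that $|\Phi(g_\bm)|\gtrsim1$ for all $\bm\in\cV$,
and the first coordinates of these $g_\bm$ are distinct.
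\end{lemma}

\begin{proof}
For every unit $c$ modulo $q$ we have
\begin{equation}\label{eq:energy}
\#\{(x_1,x_2,x_3,x_4)\in\cM^4:x_1x_2\equiv cx_3x_4\bmod q\}\lesssim q,
\end{equation}
since $x_3,x_4$ determine the integer $x_1x_2$ up to $\lesssim1$ choices.

For a pair $p=(m,m')\in\cM^2$ put
$$
\cT_p=\sum_{|h|<M}\theta_h\overline{\Phi(g_{p,h})}\,\pi(g_{p,h}),
\qquad\cT=\sum_p\cT_p.
$$
By~\eqref{eq:Phi},
$$
(\cT_p\phi)(mn')=\phi(m'n')\sum_{n\bmod q}\omega(n'-n)
\alpha(mn)\overline{\alpha(m'n)}.
$$
Hence $\|\cT_p\|\le1$, and
$$
\langle\cT\phi,\phi\rangle=\EE_{n'}\sum_{n\bmod q}\omega(n'-n)
\biggl|\sum_{m\in\cM}\alpha(mn)\overline{\phi(mn')}\biggr|^2\ge0.
$$
Thus $\cT$ is positive semidefinite. Since $\langle\cT\alpha,\alpha\rangle=\Xi$
and $\langle\alpha,\alpha\rangle\le1$, we deduce that
\begin{equation}\label{eq:trace}
\sum_{p_1,p_2,p_3}\tr(\cT_{p_1}\cT_{p_2}\cT_{p_3})
=\tr\cT^3\ge\Xi^3\gtrsim q^3.
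\end{equation}

The trace of $\pi(s,\xi)$ is $\fc_q(\xi)$ if $s=1$, and zero otherwise. Write
$p_i=(m_i,m_i')$. Then a term of~\eqref{eq:trace} vanishes unless
\begin{equation}\label{eq:cycle}
m_1m_2m_3\equiv m_1'm_2'm_3'\bmod q,
\end{equation}
and every term is at most $q$ in absolute value.

Call $(x,y)\in\cM^2$ \emph{thin} if $\max\{x,y\}/\gcd(x,y)\le M/K_2$. There are
$O(M^2/K_2)$ thin pairs. By~\eqref{eq:energy}, the number of solutions
of~\eqref{eq:cycle} in which one of $(m_1',m_2)$, $(m_2',m_3)$, $(m_3',m_1)$ is
thin is $\lesssim q^2/K_2$. The exponent here does not depend on $K_2$, so these
solutions may be dropped from~\eqref{eq:trace}.

Consider one of the remaining solutions, and write $g_i=g_{p_i,h_i}$. The second
coordinate of $g_1g_2$ is $(h_1m_2+h_2m_1')\overline{m_1m_2}$. It determines the
integer $h_1m_2+h_2m_1'$ up to $\lesssim1$ choices. As $(m_1',m_2)$ is not thin,
that integer determines $(h_1,h_2)$ up to $O(K_2)$ choices. So, for fixed $h_3$,
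$$
\sum_{h_1,h_2}|\tr\pi(g_1g_2g_3)|\lesssim\sum_{\xi\bmod q}|\fc_q(\xi)|\lesssim q.
$$
The same holds for fixed $h_1$ or $h_2$, because the trace is invariant under
cyclic shifts. The inequality $3xyz\le x^3+y^3+z^3$ now gives
$$
\tr(\cT_{p_1}\cT_{p_2}\cT_{p_3})\lesssim
q\sum_{i=1}^3\sum_{|h|<M}|\Phi(g_{p_i,h})|^3.
$$
By~\eqref{eq:energy}, each $p_i$ occurs in $\lesssim q$ solutions
of~\eqref{eq:cycle}. Hence~\eqref{eq:trace} and~\eqref{eq:Pars} imply
$$
q\lesssim\sum_\bm|\Phi(g_\bm)|^3\le\sum_p\max_{|h|<M}|\Phi(g_{p,h})|.
$$
There are $\lesssim q$ pairs $p$, so the maximum is $\gtrsim1$ for $\gtrsim q$
of them. By~\eqref{eq:energy} with $c=1$ and Cauchy's inequality, these pairs
give $\gtrsim q$ distinct classes $m'\overline m$. Choose one triple for each
class.
\end{proof}

\begin{lemma}\label{lem:tensor}
Under the hypotheses of Lemma~\ref{lem:cube}, the bound~\eqref{eq:line} holds.
\end{lemma}

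\begin{proof}
We identify the triples in $\cV$ with their images in $\cG$. The vector
$\pi(g)\alpha\otimes\pi(g^{-1})\alpha$ has inner product $|\Phi(g)|^2$ with
$\alpha\otimes\alpha$. Summing over $g\in\cV$ and applying Cauchy's inequality,
we get
$$
q^2\lesssim\biggl\|\sum_{g\in\cV}\pi(g)\alpha\otimes\pi(g^{-1})\alpha\biggr\|^2
\le\sum_{g,g'\in\cV}|\Phi(g^{-1}g')|\,|\Phi(g'g^{-1})|.
$$
Thus for $\gtrsim q^2$ pairs $(g,g')$, both $\gamma=g^{-1}g'$ and
$\gamma'=g'g^{-1}$ satisfy $|\Phi|\gtrsim1$. These two elements have the same
first coordinate, say $\gamma=(t,\zeta)$ and $\gamma'=(t,\zeta')$.

There are $\lesssim q/K_3$ classes $t$ with $(t-1,q)>K_3$, and each arises from
at most $q$ pairs $(g,g')$. We discard these pairs. By~\eqref{eq:Pars}, only
$\lesssim q$ values of $(\gamma,\gamma')$ occur. Hence one value arises from
$\gtrsim q$ pairs, and so from $\gtrsim q$ elements $g=(s,\xi)$. For these we
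have $g\gamma=\gamma'g$, that is, $\xi+s\zeta\equiv\zeta'+t\xi$. The
corresponding triples therefore lie in the lattice
$$
\{(m,m',h)\in\ZZ^3:-\zeta'm+\zeta m'+(1-t)h\equiv0\bmod q\},
$$
whose covolume is at least $q/K_3$.

This lattice has $\gtrsim M^2$ points of length at most $2M$. If
$\ell_3\le2M$, then~\eqref{eq:lattice} would allow only $\lesssim M^3/q\approx M$
of them. So $\ell_3>2M$, and~\eqref{eq:lattice} gives
$M^2\lesssim M+M^2/(\ell_1\ell_2)$. Thus $\ell_1\ell_2\lesssim1$. All our triples
lie in the plane spanned by two lattice vectors of lengths $\ell_1,\ell_2$. Let
$\bw$ be the cross product of these vectors. Then $0<|\bw|\lesssim1$, and
$\bw\cdot\bm=0$ implies $g_\bm\in\cL_\bw$. This proves~\eqref{eq:line}.
\end{proof}

The following lemma completes the proof of Proposition~\ref{prop:II}.

\begin{lemma}
If~\eqref{eq:line} holds, then $\alpha$ is structured.
\end{lemma}

\begin{proof}
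If $w_3=0$, then only $\lesssim1$ values of $s$ occur on $\cL_\bw$,
and~\eqref{eq:Pars} contradicts~\eqref{eq:line}. So $w_3\ne0$. Put $k=(w_3,q)$
and $r=kq$, and choose an integer $u$ with $uw_3\equiv k\bmod q$. Note that $r$
and $q$ have the same prime factors. For $(s,\xi)\in\cL_\bw$, with
$1\le s\le q$, there is an integer $j$ such that
$$
\frac\xi q=-\frac{u(w_1+w_2s)}r+\frac jk.
$$
The pair $(s,j\bmod k)$ determines $\xi$. Put $\theta=-uw_2/r$, and define
functions modulo $r$ by
$$
\phi(x)=\alpha(x)\e(\theta x),\qquad\phi_j(x)=\alpha(x)\e(uw_1x/r-jx/k).
$$
Then $\Phi(s,\xi)=r^{-1}\sum_{x\bmod r}\phi(sx)\overline{\phi_j(x)}$. Hence, for
some $j$,
$$
q\lesssim\sums_{s\bmod r}
\biggl|\frac1r\sum_{x\bmod r}\phi(sx)\overline{\phi_j(x)}\biggr|^2
\le r\max_{\chi\bmod r}\biggl|\frac1r\sum_{x\bmod r}\phi(x)\chi(x)\biggr|^2.
$$
The second inequality is Parseval's identity on $(\ZZ/r\ZZ)^*$.

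Fix a character $\chi$ attaining the maximum, and put $d=k|w_3|$. Then
$d\theta\equiv\pm kw_2/q\bmod1$. Write $x=a+qi$ with $0\le a<q$ and $0\le i<k$.
We may fix $i$ and the class of $a$ modulo $d$ at a cost $\lesssim1$. For
$(a,q)=1$ we have
\begin{equation}\label{eq:shift}
\chi(a+qi)=\chi(a)\chi(1+qi\overline a),
\end{equation}
where $\overline a$ is the inverse modulo $r$. The last factor has modulus $1$
and depends only on $i$ and on $a\bmod k$. Moreover, $\e(\theta a)$ has total
variation $\lesssim1$ on a progression of difference $d$ in $[0,q)$. Partial
summation gives~\eqref{eq:struct}.
\end{proof}

\section{Type I sums and sums of Kloosterman sums}\label{sec:I}

We use the following standard consequence of the Kuznetsov formula.

\begin{lemma}\label{lem:Kuz}
Let $C\ge1$ and $Z\ge2$. Let $m,n$ be nonzero integers with $|mn|\le Z^2C^2$.
Let $H$ be smooth and supported on $[C/2,2C]$, with $H^{(j)}\ll_j(Z/C)^j$ for
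all $j\ge0$. Then the Kloosterman sums $S(m,n;c)$ satisfy
$$
\sum_cS(m,n;c)H(c)\ll_\eps Z^{O(1)}C^{1+\eps}|mn|^{7/64}.
$$
\end{lemma}

\begin{proof}
Apply the Kuznetsov formula for $\mathrm{SL}_2(\ZZ)$, with the appropriate sign
\cite[Theorem~1]{DI}, to the test function $\phi$ defined by
$\phi(4\pi|mn|^{1/2}/c)=cH(c)/C$. It is supported where $y\asymp Y$, for some
$Y$ with $C^{-1}\ll Y\ll Z$. By~\cite[Lemma~7.1]{DI}, its Bessel transforms are
$\ll Z^{O(1)}(\log2C)(1+|t|)^{-5/2}$, where $t$ is the spectral parameter or the
weight. There are no exceptional eigenvalues. The Hecke eigenvalues at $n$ are
$O(|n|^{7/64+\eps})$, by the bounds of Kim--Sarnak~\cite{Kim} and Deligne. After
these are factored out, the spectrum up to height $T$ has total weight $O(T^2)$,
by~\cite[Theorem~2]{DI} applied to the first coefficient. The bound follows.
\end{proof}

In the next two lemmas we suppose that $C\approx q$, that $V$ is smooth and
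supported on $[1/2,2]$ with $V^{(j)}\ll_jK^j$, and that
$$
E(x)=\sum_cV(c/C)\frac{\fc_c(x)}c.
$$
Since $|\fc_c(x)|\le(c,x)$, we have $E(x)\ll\tau(x)$ for $x\ge1$.

\begin{lemma}\label{lem:corr}
Let $1\le L\le q$. Let $W$ be smooth and supported on $[0,2]$, with
$W^{(j)}\ll_jL^j$. For $0<|h|\ll q^2$ we have
$$
\sum_xW(x/q^2)E(x+h)\overline{E(x)}\lesssim L^{O(1)}q^{5/4}.
$$
\end{lemma}

\begin{proof}
Open the Ramanujan sums and apply Poisson summation in $x$. The sum becomes
$$
\sum_{c,c'}\frac{q^2V(c/C)\overline{V(c'/C)}}{cc'}\sums_{r\bmod c}\e(hr/c)
\sum_{\substack{r'\in\ZZ\\(r',c')=1}}\widehat W\Bigl(\frac{q^2(r'c-rc')}{cc'}\Bigr),
$$
where $\widehat W(\xi)=\int W(y)\e(-\xi y)\,dy$. If $r'c=rc'$, then $c=c'$ and
$r=r'$. These terms contribute $\ll q^2C^{-2}\sum_{c\le2C}|\fc_c(h)|\lesssim q$.

In the other terms we remove the condition $(r',c')=1$ by M\"obius inversion.
Write $r'=tr''$, $c'=tc''$ and $\Delta=r''c-rc''$. For given $c,r$, the pairs
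$(r'',c'')$ correspond to the pairs $(\Delta,c'')$ with
$c''\equiv-\Delta\overline r\bmod c$. We obtain
$$
\sum_{t\ge1}\mu(t)\sum_{\Delta\ne0}\sum_c\sums_{r\bmod c}\e(hr/c)
\sum_{c''\equiv-\Delta\overline r\bmod c}G(c,c''),
$$
where
$$
G(c,c'')=\frac{q^2V(c/C)\overline{V(tc''/C)}}{tcc''}\,
\widehat W\Bigl(\frac{q^2\Delta}{cc''}\Bigr).
$$
The argument of $\widehat W$ has size $\asymp q^2t|\Delta|/C^2$. By rapid decay,
the terms with $t|\Delta|>(KL)^{O(1)}$ are negligible. For the rest, Poisson
summation in $c''$ turns the sum over $c,r,c''$ into
$$
\sum_{n\in\ZZ}\sum_cS(h,-n\Delta;c)H_n(c),\qquad
H_n(c)=\int G(c,cy)\e(-ny)\,dy.
$$
The integrand is supported where $c\asymp C$ and $y\asymp1/t$, and it is
$\lesssim1$. Each application of $c\,\partial_c$ or $\partial_y$ to $G(c,cy)$
costs a factor $(KL)^{O(1)}$. So there is $Z=(KL)^{O(1)}$ such that the terms
with $|n|>Z$ are negligible, and $H_n^{(j)}\ll_jZ(Z/C)^j$. For $n=0$ we have
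Ramanujan sums, which contribute $\lesssim Zq$. For $n\ne0$,
Lemma~\ref{lem:Kuz} gives the bound $\lesssim Z^{O(1)}q^{1+7/32}$. Summing over
$t$, $\Delta$ and $n$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:Farey}
There is an absolute constant $\eta>0$ such that, for every admissible
$(\alpha,\beta)$,
$$
\sum_xf(x)E(x)\lesssim q^{2-\eta}.
$$
\end{lemma}

\begin{proof}
Put $z_b=\sum_{a<q}\alpha(a)E(a+qb)$. By Cauchy's inequality it suffices to show
that $\sum_{b<q}|z_b|^2\lesssim q^{3-2\eta}$. Let $L\le q$ be a large integer.
Since $\alpha(0)=0$, the terms with $b<q/L$ contribute $\lesssim q^3/L$.

Fix a real smooth function $\rho$ that is supported on $[-1/2,3/2]$ and equals
$1$ on $[0,1]$. For $1\le j<L$ put
$$
\rho_j(b)=\rho(Lb/q-j),\qquad U_j(a,y)=\sum_b\rho_j(b)E(a+qb)\e(by).
$$
By Parseval's identity,
$$
\sum_{q/L\le b<q}|z_b|^2\le\int_0^1\sum_j
\biggl|\sum_{a<q}\alpha(a)U_j(a,y)\biggr|^2dy\le q\int_0^1\|\Gamma(y)\|\,dy,
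$$
where $\|\Gamma(y)\|$ is the operator norm of the Gram matrix
$$
\Gamma_{ij}(y)=\sum_{a<q}U_i(a,y)\overline{U_j(a,y)}
=\sum_{|k|\ll q}R_{ij}(k)\e(ky).
$$
Here
$$
R_{ij}(k)=\sum_{a<q}\sum_b\rho_i(b+k)\rho_j(b)E(a+qb+qk)\overline{E(a+qb)}.
$$
The matrix $R(0)$ is tridiagonal with entries $\lesssim q^2/L$, so its norm is
$\lesssim q^2/L$.

Now let $k\ne0$ and put $W(y)=\rho(Ly+Lk/q-i)\rho(Ly-j)$. For $x=a+qb$, the
weight in $R_{ij}(k)$ is $W(b/q)=W(x/q^2)+O(L/q)$. Hence Lemma~\ref{lem:corr},
with $h=qk$, gives $R_{ij}(k)\lesssim L^Aq^{5/4}$ for an absolute constant
$A\ge1$. We bound the operator norm by the Hilbert--Schmidt norm and use
Parseval's identity again:
$$
\int_0^1\|\Gamma(y)-R(0)\|\,dy\le
\biggl(\sum_{i,j}\sum_{k\ne0}|R_{ij}(k)|^2\biggr)^{1/2}\lesssim L^{A+1}q^{7/4}.
$$
Altogether $\sum_{b<q}|z_b|^2\lesssim q^3(L^{-1}+L^{A+1}q^{-1/4})$. Take
$L=\lfloor q^{1/(4A+8)}\rfloor$.
\end{proof}

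\begin{proposition}\label{prop:I}
Let $(\alpha,\beta)$ be admissible. Suppose that one of the following holds:
\begin{itemize}
\item[$(i)$] $u_m\lesssim1$, and $u_m$ is supported on $m\ll q^{1/2}$;
\item[$(ii)$] $u_m=V(m/M)$, where $M\lesssim q$, and $V$ is smooth and supported
on $[1/2,2]$ with $V^{(j)}\ll_jK^j$.
\end{itemize}
If $\bigl|\sum_xf(x)\sum_{m\mid x}u_m\bigr|\gtrsim q^2$, then
$\bigl|\sum_{a\in\cP}\alpha(a)\bigr|\gtrsim q$ for some arithmetic progression
$\cP\subseteq[0,q)$ of difference $\lesssim1$.
\end{proposition}

\begin{proof}
Since $\mathbf 1_{m\mid x}=m^{-1}\sum_{c\mid m}\fc_c(x)$, we have
$$
\sum_{m\mid x}u_m=\sum_{t\ge1}\frac1t\sum_cu_{ct}\frac{\fc_c(x)}c.
$$
Put $A(\theta)=\sum_{a<q}\alpha(a)\e(a\theta)$ and
$B(\theta)=\sum_{b<q}\beta(b)\e(b\theta)$. Then there are $t$ and $C$ such that
\begin{equation}\label{eq:AB}
\biggl|\sum_{c\asymp C}\frac{u_{ct}}c\sums_{r\bmod c}A(r/c)B(qr/c)\biggr|
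\gtrsim q^2.
\end{equation}
In case~$(i)$ we have split dyadically, and $C\ll q^{1/2}$. In case~$(ii)$ we
have $C=M/t$, and the sum is over all $c$.

The large sieve gives $\sum_{c\asymp C}\sum_r^*|A(r/c)|^2\ll(q+C^2)q$. As $r$
runs modulo $c$, the point $qr/c$ takes $c/(c,q)$ equally spaced values modulo
$1$, each $(c,q)$ times. Therefore
$$
\sum_{c\asymp C}\sum_{r\bmod c}|B(qr/c)|^2
\le q\sum_{c\asymp C}\bigl((c,q)q+c\bigr)\lesssim q^2C.
$$
So the left side of~\eqref{eq:AB} is $\lesssim q^2(1/C+C/q)^{1/2}$. This forces
$C\lesssim1$ or $C\approx q$. The second alternative can occur only in
case~$(ii)$, and there Lemma~\ref{lem:Farey} excludes it. Thus
$|A(r/c)|\gtrsim q$ for some $c\lesssim1$. We take for $\cP$ a suitable class
modulo $c$.
\end{proof}

\section{Character sums in almost all short intervals}\label{sec:short}

Let $d\lesssim1$ and $k\mid(d,q)$, and let $\chi$ be a character modulo $kq$.
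We write $\fm(P)$ for the mean value of a periodic function $P$.

\begin{lemma}\label{lem:smooth}
Let $P$ have period $d$, with $|P|\le1$, and let $W$ be a bump. For
$1\le N\ll q^2$ and $|t|\lesssim q$ we have
$$
\sum_n\chi(n)P(n)W(n/N)n^{-it}=\fm(\chi P)\int W(y/N)y^{-it}\,dy+O^*(q).
$$
\end{lemma}

\begin{proof}
The Dirichlet series of $\chi P$ is a bounded linear combination of $\lesssim1$
functions $d_0^{-s}L(s,\chi\chi')$, where $d_0\mid d$ and $\chi'$ is a character
modulo $d/d_0$. Its residue at $s=1$ is $\fm(\chi P)$. Use Mellin inversion and
move the contour to $\Re s=0$. On that line the convexity bound gives
$L(s+it,\chi\chi')\lesssim q(1+|s|)$.
\end{proof}

\begin{proposition}\label{prop:short}
Let $J_b\subseteq[qb,q(b+1))$ be intervals, and let
$\psi(n)=\chi(n)\mathbf 1_{n\equiv r\bmod d}$. It is not possible that
\begin{equation}\label{eq:short}
\sum_{b<q}\biggl|\sum_{n\in J_b}\varpi(n)\psi(n)\biggr|\gtrsim q^2.
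\end{equation}
\end{proposition}

\begin{proof}
Assume~\eqref{eq:short}. After a smooth dyadic partition, the same bound holds
with $\varpi(n)\psi(n)$ replaced by $c_n=\varpi(n)\psi(n)V(n/X)$. Here $V$ is a
bump and $q^2\lesssim X\le2q^2$. We may assume that $J_b\subseteq[X/2,2X]$. Put
$$
D(t)=\sum_nc_nn^{-it},\qquad T=qK_4.
$$

Fix a Schwartz function $\phi$ with $\int\phi=1$ such that
$\int\phi(v)e^{-itv}\,dv=0$ for $|t|\ge1$. Put
$S(v)=T\sum_nc_n\phi(T(v-\log n))$. By the decay of $\phi$,
$$
\sum_{n\in J_b}c_n=\int_{\log J_b}S(v)\,dv+O^*(1+X/T),
$$
with an exponent that does not depend on $K_4$. We sum over $b$ and apply
Cauchy's inequality and Plancherel's theorem. This gives
\begin{equation}\label{eq:L2}
\int_{-T}^T|D(t)|^2\,dt\gg\int_\RR|S(v)|^2\,dv\gtrsim q^4.
\end{equation}
We shall prove that
\begin{equation}\label{eq:two}
\int_{-T}^T|D(t)|^{8/5}\,dt\lesssim q^{16/5}
\qquad\text{and}\qquad\max_{|t|\le T}|D(t)|\lesssim q^{7/4}.
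\end{equation}
These bounds give $\int_{-T}^T|D|^2\lesssim q^{39/10}$, which
contradicts~\eqref{eq:L2}.

For the first bound we may replace $\varpi$ by a piece, by Lemma~\ref{lem:HB}.
We may assume that $X'=N_1\cdots N_j\asymp X$. There are two cases.

\smallskip
\textsc{Case 1}: some subproduct of the $N_i$ lies in $[q^{1/4},X'q^{-1/4}]$.
Then $X'=MN$ for complementary subproducts with $M\ge q^{1/4}$ and
$N\gtrsim q$. Split the first variable into classes modulo $d$, and remove $V$
by Mellin inversion. It then suffices to treat a product $A(t)B(t)$ of Dirichlet
polynomials of lengths $O(M)$ and $O(N)$, with coefficients $\lesssim1$, on any
interval of length $2T$. The mean value theorem~\cite[Theorem~9.1]{IK} gives
$\int|A|^8\lesssim M^8$ and $\int|B|^2\lesssim N^2$. By H\"older's inequality,
$\int|AB|^{8/5}\lesssim(MN)^{8/5}$.

\smallskip
\textsc{Case 2}: no subproduct lies in that interval. Then exactly one $N_i$
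exceeds $X'q^{-1/4}$, and the product of the others is less than $q^{1/4}$. We
apply Lemma~\ref{lem:smooth} to the long variable, which carries a smooth
weight. The polynomial is then $\lesssim q^2(1+|t|)^{-1}+q^{5/4}$, and this
suffices.

\smallskip
We turn to the second bound in~\eqref{eq:two}. By Theorem~\ref{thm:QRH} and the
Borel--Carath\'eodory and three circles theorems, every character $\chi_1$
modulo $q_1$ satisfies
$$
\frac1{L(s,\chi_1)},\ \frac{L'}L(s,\chi_1)\ll_\eps\bigl(q_1(2+|\Im s|)\bigr)^\eps
\qquad(\Re s\ge7/8+\eps),
$$
the second bound holding away from the pole. To treat $\mu$, write $n=d_0n'$
with $d_0=(r,d)$, so that $\mu(n)=\mu(d_0)\mu(n')\mathbf 1_{(n',d_0)=1}$. Detect
the class of $n'$ by characters modulo $d/d_0$, and move the contour to
$\Re s=7/8+\kappa$. This gives $D(t)\lesssim X^{7/8}$ when $\varpi=\mu\chi_0$.

In the same way, with $I(t)=\int V(y/X)y^{-it}\,dy$,
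$$
\sum_n\Lambda(n)\psi(n)V(n/X)n^{-it}=\fm^*(\psi)I(t)+O^*(X^{7/8}),
$$
where $\fm^*(\psi)$ is the mean of $\psi$ over the reduced classes modulo $kqd$.
By~\eqref{eq:model} and Lemma~\ref{lem:smooth},
$$
\sum_n\Lambda_q^\sharp(n)\psi(n)V(n/X)n^{-it}
=\fm(\Lambda_q^\sharp\psi)I(t)+O^*(q^{5/4}).
$$
It remains to compare the two means. Let $d_1$ be the largest divisor of $d$
coprime to $q$. If $c$ is squarefree and coprime to $q$, and $c\nmid d_1$, then
$\fm(\fc_c\psi)=0$ by the Chinese remainder theorem. Moreover $d_1\le q^{1/4}$,
and
$$
\sum_{c\mid d_1}\frac{\mu(c)}{\varphi(c)}\fc_c(n)
=\frac{d_1}{\varphi(d_1)}\mathbf 1_{(n,d_1)=1}.
$$
Hence $\fm(\Lambda_q^\sharp\psi)=\fm^*(\psi)$, and the main terms cancel.
\end{proof}

\section{Proof of Theorems~\ref{thm:mu} and~\ref{thm:Lambda}}

We first assemble the inverse theorem. It does not depend on
Theorem~\ref{thm:QRH}.

\begin{proposition}\label{prop:inverse}
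If $(\alpha,\beta)$ is admissible and
$\bigl|\sum_x\varpi(x)f(x)\bigr|\gtrsim q^2$, then $\alpha$ is structured.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:HB} we may replace $\varpi$ by a piece, and then
$N_1\cdots N_j\approx q^2$. Let $K_1$ be as in Proposition~\ref{prop:II}, and
put $Y=q/(64K_1)$. Suppose that some subproduct $N'$ of the $N_i$ lies in
$[Y^{1/2},Y]$. Then Proposition~\ref{prop:II} applies with
$M=\lfloor64N'\rfloor$, after the coefficients are divided by $K$.

Suppose that there is no such subproduct. Multiplying the $N_i$ below $Y^{1/2}$
one at a time, we see that their product is below $Y^{1/2}$. All the other $N_i$
exceed $Y$, so they carry smooth weights, and there are one or two of them.

\smallskip
\textsc{Case 1}: there is one long factor. Our sum is
\begin{equation}\label{eq:last}
\sum_{m,n}u_mV(n/N)f(mn),
\end{equation}
where $V$ is a bump and $u_m$ is as in Proposition~\ref{prop:I}$(i)$. Write
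$V(y)=\int\widetilde V(t)y^{it}\,dt$ with $\widetilde V$ rapidly decreasing.
Then, for some $|t|\le K$,
$$
\biggl|\sum_xf(x)x^{it}\sum_{m\mid x}u_mm^{-it}\biggr|\gtrsim q^2.
$$
For $x=a+qb$ we replace $x^{it}$ by $(q(b+1))^{it}$. The total error is
$\lesssim q$, and the new factor is absorbed into $\beta$. Now
Proposition~\ref{prop:I} gives~\eqref{eq:struct} with $k=1$ and $\chi=\chi_0$.

\smallskip
\textsc{Case 2}: there are two long factors. Both have size $\approx q$, and the
product $l$ of the short variables is $\lesssim1$. Fix $l$, apply~\eqref{eq:dil},
and fix $j$; this costs a factor $\lesssim1$. The pair $(\alpha_j,\beta_j)$ is
admissible. We reach a sum~\eqref{eq:last} for this pair, in which $u_m$ is
given by a bump at a scale $M\approx q$. The twisted coefficients $u_mm^{-it}$
are then a constant multiple of a sequence as in
Proposition~\ref{prop:I}$(ii)$. Arguing as in Case~1, we find a progression of
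difference $\lesssim1$ on which the sum of $\alpha_j$ is $\gtrsim q$ in absolute
value. Intersect it with the interval $\lfloor la/q\rfloor=j$ and apply the map
$a\mapsto la-jq$. This gives~\eqref{eq:struct} for $\alpha$.
\end{proof}

We claim that, for large $q$,
\begin{equation}\label{eq:claim}
\|\varpi\|_q<q/K.
\end{equation}
Suppose that $\sigma=\|\varpi\|_q\ge q/K$. Choose real singular vectors with
$\|\alpha\|_2^2=\|\beta\|_2^2=q$, so that
\begin{equation}\label{eq:sing}
\sum_{b<q}\varpi(a+qb)\beta(b)=\sigma\alpha(a),\qquad
\sum_{a<q}\varpi(a+qb)\alpha(a)=\sigma\beta(b).
\end{equation}
These equations show that $\alpha,\beta\lesssim1$ pointwise, and that $\alpha$
is supported on the units modulo $q$. Also $\sum_x\varpi(x)f(x)=\sigma q$. After
rescaling, Proposition~\ref{prop:inverse} shows that $\alpha$
satisfies~\eqref{eq:struct}.

Multiply the first equation in~\eqref{eq:sing} by $\chi(a)$ and sum over
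$a\in\cP$. This gives
$$
\sum_{b<q}\biggl|\sum_{a\in\cP}\varpi(a+qb)\chi(a)\biggr|\gtrsim q^2.
$$
Since $k\mid d$, the identity~\eqref{eq:shift} allows us to replace $\chi(a)$ by
$\chi(a+qb)$ without changing the absolute value of the inner sum. The set
$qb+\cP$ is the intersection of an interval $J_b$ with a class modulo $d$.
Choosing the class with the largest total contribution, we
obtain~\eqref{eq:short}. This contradicts Proposition~\ref{prop:short}
and proves~\eqref{eq:claim}.

The operator norm of a matrix is at most its Hilbert--Schmidt norm. Hence
$\|\Lambda-\Lambda\chi_0\|_q\ll(\log q)^2$, and Theorem~\ref{thm:Lambda} follows
from~\eqref{eq:claim}.

For Theorem~\ref{thm:mu}, write $F_l(n)=F(n/l)\mathbf 1_{l\mid n}$.
In~\eqref{eq:dil} we have $\|\alpha_j\|_2\le\|\alpha\|_2$ and
$\sum_j\|\beta_j\|_2^2=\|\beta\|_2^2$. Therefore
$\|F_l\|_q\le l^{1/2}\|F\|_q$. If $|F|\le1$, then also
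$\|F_l\|_q\le ql^{-1/2}$, and so $\|F_l\|_q\le(q\|F\|_q)^{1/2}$. Since
$\mu=\sum_{l\mid q}\mu(l)(\mu\chi_0)_l$, we conclude that
$$
\|\mu\|_q\le\tau(q)\,q^{1-\kappa/2}\ll q^{1-\kappa/3}.
$$
Finally, $\lambda=\sum_d\mu_{d^2}$. The terms with $d>D$ add up to a function
that is bounded by $\tau$ and is supported on at most $q^2/D$ integers below
$q^2$. Thus
$$
\|\lambda\|_q\ll D^2\|\mu\|_q+q^{1+\eps}D^{-1/2}.
$$
Taking $D=q^{\kappa/9}$ completes the proof, with $\delta=\kappa/20$. \qed

\end{document}
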